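\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\ti}{\tilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

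\num​berwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[4D Zakharov with infinite mass]{Failure of scattering for the 4D Zakharov system in the homogeneous energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the four dimensional Zakharov system inside the potential well of the ground state scatter if their mass is finite. This is due to Guo and Nakanishi for radial data, and to Candy and Nakanishi in general. For the energy-critical nonlinear Schr\"odinger equation the mass is not needed. We prove that for the Zakharov system it is. Scattering fails in $\dot H^1\times L^2$ for arbitrarily small smooth data, and the non-scattering data are dense in the whole potential well. In the small examples, almost all the energy travels forever at $4/3$ times the speed of sound, within a region of diameter $o(t)$. The main ingredient is a free Schr\"odinger wave of arbitrarily small energy which binds a Langmuir wave packet to an ion sound wave packet for all time.
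\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\subsection{The Zakharov system with infinite mass}
The Zakharov system describes the interaction between the envelope $u$ of a Langmuir wave and the ion density $n=\re N$. With the sound speed normalized to $1$ and $D:=\sqrt{-\De}$, it reads
\EQ{\label{Zak}
 (i\p_t-\De)u=(\re N)u,\qquad (i\p_t+D)N=D|u|^2,\qquad (t,x)\in\R\times\R^4.}
By the Sobolev inequality, the Hamiltonian
\EQ{
 E_Z(u,N):=\int_{\R^4}|\na u|^2+\frac{|N|^2}{2}-\re N|u|^2\,dx}
is continuous on the homogeneous energy space
\EQ{
 \cH:=\dot H^1\times L^2,\qquad \dot H^1:=\{\fy\in L^4(\R^4)\mid \na\fy\in L^2\}.}
The ground state is the static solution $(W,W^2)$, where $W=(1+|x|^2/8)^{-1}$. It belongs to $\cH$, but its mass $\|W\|_2^2$ is infinite. It bounds the potential well
\EQ{\label{well}
 \cW:=\{(\fy,\psi)\in\cH\mid E_Z(\fy,\psi)<E_Z(W,W^2),\ \|\psi\|_2<\|W^2\|_2\},}
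an open neighborhood of $0$ in $\cH$. We say that $u$ \emph{scatters} if $e^{it\De}u(t)$ converges in $\dot H^1$ as $t\to\I$, and that $N$ \emph{scatters} if $e^{-itD}N(t)$ converges in $L^2$.

For data of finite mass, the dynamics in $\cW$ is now understood. Bejenaru, Guo, Herr and Nakanishi \cite{BGHN} proved scattering for small data in $H^1\times L^2$. Guo and Nakanishi \cite{GN} proved it for all radial data in $\cW\cap(H^1\times L^2)$. Without symmetry, global existence was obtained by Candy, Herr and Nakanishi \cite{CHN2}, and Candy \cite{C} reduced scattering to a rigidity statement. Finally, Candy and Nakanishi \cite[Theorem 1.1]{CN} proved that
\EQ{\label{CNthm}
 &\text{every datum in $\cW\cap(H^1\times L^2)$ generates a global solution,}\\
 &\text{which scatters in $H^1\times L^2$.}}

The model for these results is the energy-critical nonlinear Schr\"odinger equation (NLS) $(i\p_t-\De)u=|u|^2u$, which is the limit of \eqref{Zak} for infinite sound speed. There the theorem of Kenig and Merle \cite{KM}, and its non-radial version by Dodson \cite{D}, hold in $\dot H^1$ with no reference to the mass. Candy and Nakanishi point out that their rigidity argument needs $u\in L^2$, and ask whether this can be dropped as for NLS.

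We show that the scattering theorem \eqref{CNthm} is false without the mass, even for small data. The reason is neither roughness nor a soliton. All our solutions lie in
\EQ{
 \cH^2:=(\dot H^1\cap\dot H^2)\times H^1,}
where the Cauchy problem has a unique maximal solution (Proposition \ref{prop:LWP}). For $L\ge1$ and $0<\beta<1$, consider the moving ball
\EQ{\label{def Om}
 \Om(t):=\{x\in\R^4\mid |x-\tfrac43te_1|\le(L+t)^\beta\},\qquad e_1:=(1,0,0,0).}
No free solution of finite energy keeps any energy in $\Om(t)$ as $t\to\I$ (Lemma \ref{lem:free}).

\begin{thm}\label{thm:small}
Let $1/2<s\le1$ and $\e,\delta\in(0,1/2)$. There exist $\beta\in(0,1)$, $L\ge1$ and smooth data $(\fy,\psi)\in\cH^2$ with
\EQ{\label{small data}
 \|\fy\|_{\dot H^s}+\|\fy\|_{\dot H^1}+\|\psi\|_2\le5\e,}
such that the solution $(u,N)$ of \eqref{Zak} with $(u,N)(0)=(\fy,\psi)$ exists for all $t\ge0$, and satisfies for all $t\ge0$
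\EQ{\label{trapped}
 &\big|\|\na u(t)\|_{L^2(\Om(t))}-\e\big|+\big|\|N(t)\|_{L^2(\Om(t))}-2\e\big|\\
 &\qquad+\|(\na u,N)(t)\|_{L^2(\R^4\setminus\Om(t))}\le\delta\e.}
In particular, neither $u$ nor $N$ scatters. Global existence for $t\ge0$ and \eqref{trapped} persist for all data $(\fy',\psi')\in\cH^2$ with $\|\fy'-\fy\|_{H^1}+\|\psi'-\psi\|_2$ small enough.
\end{thm}

The same phenomenon occurs arbitrarily close to every scattering solution of finite mass, whatever its size.

\begin{thm}\label{thm:dense}
Let $(u_*,N_*)$ be a solution\footnote{In the sense of \cite[Definition 7.1]{GN}. These solutions agree with those of \cite{CHN1,CN}, by the uniqueness proved in \cite{CHN1}.} of \eqref{Zak} in $H^1\times L^2$ on $[0,\I)$ that scatters in $H^1\times L^2$. Let $1/2<s\le1$. Then every neighborhood of $(u_*,N_*)(0)$ in $(\dot H^s\cap\dot H^1)\times L^2$ contains a datum in $\cH^2$ whose solution exists for all $t\ge0$ and satisfies, for some $L\ge1$ and $\beta\in(0,1)$,
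\EQ{\label{trapped2}
 \liminf_{t\to\I}\|\na u(t)\|_{L^2(\Om(t))}>0,\qquad \liminf_{t\to\I}\|N(t)\|_{L^2(\Om(t))}>0.}
\end{thm}

Since $\cW$ is open and $H^1\times L^2$ is dense in $\cH$, combining this with \eqref{CNthm} gives

\begin{cor}\label{cor:dense}
The data whose solutions exist for all $t\ge0$, and for which neither $u$ nor $N$ scatters, are dense in $\cW$ for the topology of $\dot H^1\times L^2$.
\end{cor}

\begin{rem}
In \eqref{trapped2} a fixed amount of the ion wave stays outside the light cone $|x|\le 7t/6$. So the failure cannot be repaired by a logarithmic correction to the phase. The trapped state is not a soliton either, since it spreads and its energy can be arbitrarily small.
\end{rem}

\begin{rem}
The following questions are not decided here. Our solutions are not radial, so scattering for radial data in $\cW$ remains possible. The restriction $s>1/2$ comes from the construction, and we prove nothing for $0<s\le1/2$. Finally, we do not address the narrower question whether $\cW$ contains solutions of infinite mass that are precompact modulo translations. Theorem \ref{thm:small} shows that excluding them would not give scattering.
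\end{rem}

\subsection{A wave packet trapped by a free Schr\"odinger wave}
It is convenient to write $N=n+iD\te$ with real $n\in L^2$ and $\te\in\dot H^1$. Then \eqref{Zak} becomes the local system
\EQ{\label{Zak loc}
 (i\p_t-\De)u=nu,\qquad \p_tn=\De\te,\qquad \p_t\te=n-|u|^2.}
Write $x=(z,y)\in\R\times\R^3$. The plane wave $\om:=e^{i(t-z)}$ solves both free equations in \eqref{Zak}, with group velocity $2$ for the first and $1$ for the second. Hence a slowly varying Schr\"odinger background $V$ couples them resonantly. If $u\approx V+A\om$ and $N\approx2B\om$, then to leading order
\EQ{\label{env}
 (i\p_t+2i\p_z-\De_y)A=VB,\qquad (2i\p_t+2i\p_z-\De_y)B=\bar VA.}
Put $\tau:=t-3z/4$. For a constant $\ka>0$, the polynomial $V=-\ka|y|^2+6i\ka\tau$ is a free Schr\"odinger wave, and \eqref{env} has the exact solution
\EQ{\label{model}
 A=B=\exp\big(-\tfrac12\sqrt\ka|y|^2-6\ka\tau^2+\tfrac{3i}2\sqrt\ka\,z\big).}
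This is a bound state moving at speed $4/3$.

To obtain finite energy, we let the trap weaken along the trajectory, so that $\ka$ is slightly larger than $z^{-2}$, and we cut it off in $y$. Up to small powers of $z$, the background needed around the distance $z$ then has amplitude $z^{-1}$, length $z$ and width $z^{1/2}$. Its $\dot H^s$ norm is about $z^{1/4-s/2}$, which is summable over dyadic $z$ exactly when $s>1/2$. The precise statement concerns the linearization of \eqref{Zak loc} at a free wave.

\begin{thm}\label{thm:trap}
Let $0<\eta\le1/200$, and let $L$ be large depending on $\eta$. There exist a solution $U\in C(\R;\dot H^1)$ of $(i\p_t-\De)U=0$ and smooth functions $u_P,n_P,\te_P$ on $[L,\I)\times\R^4$, the last two real, with the following properties for $t\ge L$. The implicit constants do not depend on $L$ or $t$.
\begin{enumerate}
\item For $s>1/2+12\eta$ we have $\|U(t)\|_{\dot H^s}\lec L^{1/4+6\eta-s/2}$. For $k\ge1$,
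\EQ{\label{U dec}
 &\|U\|_\I\lec t^{-1+6\eta},\qquad \|\na^kU\|_\I\lec t^{-3/2+6\eta},\\
 &\|U\|_4\lec t^{-3/8+6\eta},\qquad \|\na^kU\|_4\lec t^{-3/4}.}
\item For every space-time derivative $\p^\alpha$ and $2\le p\le\I$,
\EQ{\label{P dec}
 \|\p^\alpha(u_P,n_P,\te_P)\|_p\lec t^{-\frac52(1-\eta)(\frac12-\frac1p)}.}
\item We have $\p_t\te_P=n_P-2\re(\bar Uu_P)$ and
\EQ{\label{lin res}
 \|(i\p_t-\De)u_P-n_PU\|_{H^1}+\|\p_tn_P-\De\te_P\|_2\lec t^{-1-\eta}.}
\item There is a function $g$ independent of $L$ such that, with $N_P:=n_P+iD\te_P$,
\EQ{\label{P shape}
 \|u_P-g\|_2+\|\na u_P+ige_1\|_2+\|N_P-2g\|_2\lec t^{-\eta}.}
As $t\to\I$, $\|g(t)\|_2\to1$ and $\|g(t)\|_{L^2(|x-\frac43te_1|>t^{1-\eta/2})}\to0$.
\end{enumerate}
\end{thm}

Since $\|U(t)\|_\I$ is not integrable in time, the passage to exact solutions cannot treat $U$ as a perturbation. We use the Hamiltonian relative to the approximate solution. In its time derivative, the coupling enters only through $\p_tU$, which is integrable.

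Several ideas are borrowed. That a slowly decaying time-dependent potential can hold a spreading state forever goes back to Yafaev's counterexample \cite{Y} to asymptotic completeness. Here the potential has to be a free wave of finite energy. The factor $e^{-6\ka\tau^2}$ in \eqref{model} is the domain wall mode of Jackiw and Rebbi \cite{JR}, and its deformation is a Gaussian wave packet in the sense of Hagedorn \cite{H}. For the Cauchy theory we differentiate the equation in time as Ozawa and Tsutsumi did \cite{OT}, and we use a simplified form of the normal form in \cite{BGHN,GN}.

\subsection{Outline of paper}
Section \ref{sect:pre} fixes the notation and records the relative energy identity. Theorem \ref{thm:trap} occupies Sections \ref{sect:env}--\ref{sect:trap}, which construct the envelope, the background and the packet in turn. Section \ref{sect:LWP} solves the Cauchy problem in $\cH^2$ with bounds that do not involve the mass. Section \ref{sect:stab} proves a stability estimate for infinite time. Theorems \ref{thm:small} and \ref{thm:dense} are proved in Section \ref{sect:fail}.

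\section{Preliminaries}\label{sect:pre}
\subsection{Notation}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^4)$, $\LR{f|g}:=\re\int\bar fg\,dx$, $\LR{t}:=(1+t^2)^{1/2}$, and $\|(u,N)\|_{\cH^2}:=\|\na u\|_{H^1}+\|N\|_{H^1}$.

Let $P_{\le\la}$ be a smooth Fourier multiplier with values in $[0,1]$, equal to $1$ for $|\xi|\le\la$ and to $0$ for $|\xi|\ge2\la$, obtained by dilating a fixed one. Put $P_{>\la}:=1-P_{\le\la}$, $P_1:=P_{\le1}$, and $P_\la:=P_{\le\la}-P_{\le\la/2}$ for dyadic $\la\ge2$. In Section \ref{sect:LWP} we abbreviate $P_\la u=u_\la$, and similarly $u_{\le\la}$ and $u_{>\la}$.

On an interval containing $t_0$, the Strichartz estimate \cite{KT} gives
\EQ{\label{Stz}
 \|v\|_{L^\I_tL^2\cap L^2_tL^4}\lec\|v(t_0)\|_2+\|(i\p_t-\De)v\|_{L^1_tL^2+L^{4/3}_tL^{8/5}+L^2_tL^{4/3}}.}

\subsection{Relative energy}
\begin{defn}\label{def:sol}
A pair $(u,N)$, with $N=n+iD\te$, is \emph{admissible} on an interval $I$ if $(u,N)\in L^\I_{\rm loc}(I;\cH^2)$ and $\p_t(u,N)\in L^\I_{\rm loc}(I;L^2\times L^2)$. Its \emph{residual} is $R=(R_1,R_2,R_3)$, where
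\EQ{
 &R_1:=(i\p_t-\De)u-nu,\quad R_2:=\p_tn-\De\te,\quad R_3:=\p_t\te-n+|u|^2,\\
 &\|R\|:=\|R_1\|_{H^1}+\|R_2\|_2+\|\na R_3\|_2.}
A \emph{solution in $\cH^2$} is an admissible pair with $R=0$.
\end{defn}
An admissible pair is continuous in $\cH$ and weakly continuous in $\cH^2$.

Let $(u,N)$ be a solution. Let $(\ti u,\ti N)$ be admissible with residual $R$, where $\|R\|$ is locally integrable. Put $(v,m,\vartheta):=(u-\ti u,n-\ti n,\te-\ti\te)$, and suppose that $v\in L^2$ at one time. Then $v\in L^\I_{\rm loc}H^2$ and
\EQ{\label{diff eq}
 &i\p_tv=\De v+nv+m\ti u-R_1,\qquad \p_tm=\De\vartheta-R_2,\\
 &\p_t\vartheta=G-R_3,\qquad G:=m-|v|^2-2\re(\bar{\ti u}v).}
Define
\EQ{\label{def E}
 \cE:=\|\na v\|_2^2+\tfrac12\|m\|_2^2+\tfrac12\|\na\vartheta\|_2^2-\LR{nv|v}-2\LR{m\ti u|v}.}

\begin{lem}\label{lem:rel}
For almost every $t$,
\EQ{\label{rel id}
 \p_t\cE&=-\LR{\p_t\ti n\,v|v}-2\LR{m\p_t\ti u|v}\\
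 &\quad+2\LR{R_1|i(\De v+nv+m\ti u)}-\LR{G|R_2}-\LR{\na\vartheta|\na R_3},\\
 \p_t\|v\|_2^2&=2\LR{iv|m\ti u-R_1}.}
\end{lem}
\begin{proof}
The regularity of admissible pairs allows us to differentiate each term of \eqref{def E}. This gives the first two terms of \eqref{rel id}, plus
\[
 -2\LR{\De v+nv+m\ti u|\p_tv}+\LR{G|\p_tm}+\LR{\na\vartheta|\na\p_t\vartheta}.
\]
Now insert \eqref{diff eq}, and use $\LR{if|f}=0$ and $G\in H^1$. The second identity is immediate, since $n$ is real.
\end{proof}

\subsection{Decay of free solutions}
Let $\cD$ be the set of pairs $(\fy,\psi)$ whose Fourier transforms lie in $C_c^\I(\R^4\setminus\{0\})$. It is dense in $\cH$ and in $H^1\times L^2$. For $(\fy,\psi)\in\cD$ and every space-time derivative $\p^\alpha$, stationary phase and interpolation with $L^2$ give
\EQ{\label{disp}
 &\|\p^\alpha(e^{-it\De}\fy,e^{itD}\psi)\|_\I\lec\LR{t}^{-3/2},\\
 &\|\p^\alpha(e^{-it\De}\fy,e^{itD}\psi)\|_4\lec\LR{t}^{-3/4}.}

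\begin{lem}\label{lem:free}
For all $(\fy,\psi)\in\cH$, $L\ge1$ and $\beta\in(0,1)$,
\[
 \|\na e^{-it\De}\fy\|_{L^2(\Om(t))}+\|e^{itD}\psi\|_{L^2(\Om(t))}\to0\qquad(t\to\I).
\]
\end{lem}
\begin{proof}
By unitarity we may assume $(\fy,\psi)\in\cD$. The first term is $O(t^{-2}t^{2\beta})$ by the dispersive estimate. For large $t$ we have $\Om(t)\subset\{|x|>7t/6\}$. There $e^{itD}\psi$ decays faster than any power of $|x|$, by non-stationary phase.
\end{proof}

\section{A Gaussian solution of the envelope system}\label{sect:env}
Fix $0<\eta\le1/200$. Constants in Sections \ref{sect:env}--\ref{sect:trap} may depend on $\eta$. For $z\ge1$, define
\EQ{\label{def V}
 &w:=z^{\eta-1},\qquad \ga:=zw^2=z^{2\eta-1},\qquad \ka:=w^2+\frac{1-\eta^2}{4z^2},\\
 &V(t,x):=-\ga-\ka|y|^2+6i\ka\tau,\qquad \tau=t-\tfrac34z.}
Note that $(i\p_t-\De_y)V=0$. The term $\ga$ was absent in \eqref{model}. It separates the two polarizations $A\pm B$, so that one of them can be eliminated.

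\subsection{Reduction to a harmonic oscillator}
In the coordinates $(z,\tau,y)$ we have $\p_\tau=\p_t$, while the $z$-derivative at fixed $\tau$ is $\p_\star:=\p_z+\frac34\p_t$. Put $A=f+h$ and $B=f-h$. Half the sum and half the difference of the equations \eqref{env} are
\EQ{\label{fh}
 \cL f-iJ_-h=0,\qquad (\cM-2\ga)h-iJ_+f=0,}
where
\EQ{
 &\cL:=2i\p_\star+\ga-\De_y+\ka|y|^2,\qquad \cM:=\cL-2\ka|y|^2,\\
 &J_\pm:=\tfrac12\p_\tau\pm6\ka\tau.}
If $\cM h$ is neglected, then $f$ solves $\cL f=(2\ga)^{-1}J_-J_+f$. Since
\[
 J_-J_+=\tfrac14\p_\tau^2+3\ka-36\ka^2\tau^2,
\]
this is a harmonic oscillator in $(\tau,y)$. We take
\EQ{\label{def f}
 f:=c(z)\exp\big(-\tfrac12p(z)|y|^2-\tfrac12q(z)\tau^2\big),}
where, with $\nu:=2-2\eta$,
\EQ{
 &p:=w+\frac{i(1-\eta)}{2z},\qquad q:=q_0w^2,\qquad q_0:=4\big(\sqrt{9-\nu^2}+i\nu\big),\\
 &\frac{2ic'}{c}=-\ga-3p+\frac{3\ka-q/4}{2\ga}.}
Direct computation gives $p^2+ip'=\ka$ and $q_0^2/4-36=2i\nu q_0$. The second identity means $-iq'=(q^2/4-36w^4)/(2\ga)$. Comparing the coefficients of $1$, $|y|^2$ and $\tau^2$, we obtain
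\EQ{\label{osc}
 \cL f-\frac{J_-J_+f}{2\ga}=\frac{18(\ka^2-w^4)}{\ga}\tau^2f.}
Moreover,
\[
 \re\frac{c'}c=-\frac32\im p-\frac{\im q}{16\ga}=-\frac{5(1-\eta)}{4z}.
\]
Hence, for a constant $c_0>0$ at our disposal,
\EQ{\label{mod f}
 &|f|=c_0w^{5/4}\exp\big(-\tfrac12|\ti y|^2-\tfrac12(\re q_0)\ti\tau^2\big),\\
 &\ti y:=w^{1/2}y,\qquad \ti\tau:=w\tau.}

\subsection{Correctors}
A \emph{symbol of order $\mu$} is a smooth function $b$ on $[1,\I)$ with $|b^{(k)}(z)|\lec_kz^{\mu-k}$ for all $k$. Let $\cG^\mu$ be the set of functions $Qf$, where $Q$ is a polynomial in $(\ti\tau,\ti y)$ whose coefficients are symbols of order $\mu$. The functions $p$, $\ka/w$ and $c'/c-i\ga/2$ are symbols of order $\eta-1$. Therefore
\EQ{\label{orders}
 \p_\tau,\ \ka\tau,\ \ka|y|^2,\ 2i\p_\star+\ga&:\ \cG^\mu\to\cG^{\mu+\eta-1},\\
 \na_y&:\ \cG^\mu\to\cG^{\mu+(\eta-1)/2},\\
 \p_t,\ \p_z&:\ \cG^\mu\to\cG^{\mu+2\eta-1}.}
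In particular, $\cL$, $\cM$ and $J_\pm$ map $\cG^\mu$ to $\cG^{\mu+\eta-1}$.

\begin{lem}\label{lem:env}
There are $A,B\in f+\cG^{-\eta}$ such that both
\[
 (i\p_t+2i\p_z-\De_y)A-VB\quad\text{and}\quad(2i\p_t+2i\p_z-\De_y)B-\bar VA
\]
belong to $\cG^{-1-\eta}$.
\end{lem}
\begin{proof}
Let $h:=h_1+h_2$, $A:=f+h$ and $B:=f-h$, where
\[
 h_1:=-\frac{iJ_+f}{2\ga}\in\cG^{-\eta},\qquad h_2:=\frac{\cM h_1}{2\ga}\in\cG^{-2\eta}.
\]
The right side of \eqref{osc} is in $\cG^{-1-2\eta}$, because $\ka^2-w^4$ has order $2\eta-4$. Hence
\[
 \cL f-iJ_-h=\Big(\cL f-\frac{J_-J_+f}{2\ga}\Big)-iJ_-h_2\in\cG^{-1-\eta}.
\]
Also $(\cM-2\ga)h-iJ_+f=\cM h_2\in\cG^{-1-\eta}$. The two expressions in the lemma are the sum and the difference of these two.
\end{proof}

\subsection{Norms at a fixed time}
Fix an even function $\chi\in C_c^\I((-1/2,1/2);[0,1])$ with $\chi=1$ on $[-1/4,1/4]$, and put $\chi_t:=\chi(\tau/t)$. On $\{|\tau|\le t/2\}$ we have $2t/3\le z\le2t$, so $w\sim t^{\eta-1}$. By \eqref{mod f}, for $F\in\cG^\mu$, $2\le p\le\I$ and large $t$,
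\EQ{\label{G norm}
 \|F(t)\|_{L^p(|\tau|\le t/2)}\lec t^{\mu-\frac52(1-\eta)(\frac12-\frac1p)}.}
We will also use the following consequence of the Gaussian decay:
\EQ{\label{G tail}
 &\text{the part of $\{|\tau|\le t/2\}$ where $|\tau|\ge t^{1-3\eta/4}$ or $|y|\ge t^{1/2}$}\\
 &\text{contributes $O(t^{-k})$ to \eqref{G norm}, for every $k$.}}
Indeed, $|\ti\tau|+|\ti y|\gtrsim t^{\eta/4}$ on that part. In particular, all terms containing a derivative of $\chi_t$ are $O(t^{-k})$.

Finally, by dominated convergence,
\[
 \|\chi_tf(t)\|_2^2=c_0^2\pi^{3/2}\int\chi_t^2\,w\,e^{-(\re q_0)w^2\tau^2}dz\to\frac{4\pi^2c_0^2}{3\sqrt{\re q_0}}\qquad(t\to\I).
\]
We choose $c_0$ so that the limit is $1$.

\section{The background wave}\label{sect:bg}
We now construct a free wave of small energy that is close to $V$ along the path of the packet. Fix $\zeta\in C_c^\I((1/2,2))$ with $\sum_{\la\in2^\Z}\zeta(z/\la)=1$ for $z>0$. For $\la\in2^\Z$ with $\la\ge L/8$, put $\rho_\la:=\la^{1/2+\eta}$ and
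\EQ{\label{def U}
 U^\la(t):=e^{-it\De}\big[\zeta(z/\la)\chi(|y|/\rho_\la)V(0,x)\big],\qquad U:=\sum_{\la\ge L/8}U^\la.}
By \eqref{def V},
\EQ{\label{U scale}
 U^\la(0,x)=\la^{-1+4\eta}g_\la(z/\la,y/\rho_\la),}
where the $g_\la$ are supported in a fixed compact set, and bounded uniformly in $\la$ together with each derivative.

\begin{lem}\label{lem:U}
$U$ satisfies part (1) of Theorem \ref{thm:trap}.
\end{lem}
\begin{proof}
Since $\rho_\la\le\la$, \eqref{U scale} gives for $s\ge0$
\EQ{\label{Ula L2}
 \|U^\la(t)\|_{\dot H^s}\lec\la^{1/4+11\eta/2}\rho_\la^{-s}.}
Summation gives the $\dot H^s$ bound. Next take the Fourier transform in $z$, and apply either the trivial bound or the dispersive estimate for $e^{-it\De_y}$ on $\R^3$. This yields, for $k\ge0$,
\EQ{\label{Ula Linf}
 \|\na^kU^\la(t)\|_\I\lec\la^{-1+4\eta}\rho_\la^{-k}\min(1,\rho_\la^2/t)^{3/2}.}
Interpolating with \eqref{Ula L2},
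\EQ{\label{Ula L4}
 \|\na^kU^\la(t)\|_4\lec\la^{-3/8+19\eta/4}\rho_\la^{-k}\min(1,\rho_\la^2/t)^{3/4}.}
If $0<a<b(1+2\eta)$, then
\[
 \sum_{\la\in2^\Z}\la^{-a}\min(1,\rho_\la^2/t)^b\lec t^{-a/(1+2\eta)}\le t^{-a(1-2\eta)}.
\]
The choices $(a,b)=(1-4\eta,\frac32)$, $(\frac32-3\eta,\frac32)$ and $(\frac38-\frac{19}4\eta,\frac34)$ give the first three bounds in \eqref{U dec}. For $k\ge1$, the right side of \eqref{Ula L4} is at most $\la^{-1/8+21\eta/4}t^{-3/4}$. This is summable, and gives the last bound.
\end{proof}

\begin{lem}\label{lem:UV}
For $t\ge L$ we have $|U-V|\lec t^{-1-\eta}$ on the set
\[
 \Sigma_t:=\{x\mid|\tau|\le t/2,\ |y|\le t^{1/2}\}.
\]
\end{lem}
\begin{proof}
We split the sum \eqref{def U} into three ranges.

For $\la\le t^{3/5}$, the dispersive estimate on $\R^4$ gives
\[
 \|U^\la(t)\|_\I\lec t^{-2}\|U^\la(0)\|_1\lec t^{-2}\la^{3/2+7\eta}.
\]
The sum over this range is $O(t^{-11/10+5\eta})$, which is admissible.

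For $t^{3/5}<\la<t/8$, write $e^{-it\De}=e^{-it\De_y}e^{-it\p_z^2}$, and expand the second factor by Taylor's formula to order $J$. The Taylor polynomial contributes a function supported in $z\le2\la<t/4$, which vanishes on $\Sigma_t$. By \eqref{U scale}, the Fourier transform of the remainder has $L^1$ norm $O(\la^{-1+4\eta}(t/\la^2)^J)$. Since $t/\la^2\le t^{-1/5}$, this range contributes $O(t^{-2})$ if $J\ge10$.

For $\la\ge t/8$, expand the whole propagator $e^{-it\De}$ to an order $J\ge1/\eta$. The remainder is bounded in the same way by
\[
 \la^{-1+4\eta}(t/\rho_\la^2)^J\lec\la^{-1+4\eta}t^{-2\eta J},
\]
so its sum is $O(t^{-2})$. Since $L$ is large, $\sum_{\la\ge t/8}U^\la(0)=V(0)$ in a neighborhood of $\Sigma_t$. Hence on $\Sigma_t$ the Taylor polynomials add up to $\sum_{j<J}(-it\De)^jV(0)/j!$. Now
\[
 V(0)-it\De_yV(0)=V(t),\qquad \De_y^2V(0)=0.
\]
The other terms are multiples of $t^j\p_z^{2j}V(0)$ with $j\ge1$, and of $t^j\p_z^{2j-2}\De_yV(0)$ with $j\ge2$. On $\Sigma_t$ each of them is $O(t^{-2+2\eta})$.
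\end{proof}

\section{The trapped wave packet}\label{sect:trap}
\begin{proof}[Proof of Theorem \ref{thm:trap}]
Part (1) is Lemma \ref{lem:U}. Let $A,B$ be given by Lemma \ref{lem:env}, and put $a:=\chi_tA$ and $b:=\chi_tB$. With $\om=e^{i(t-z)}$, define
\EQ{\label{def P}
 &u_P:=a\om+\tfrac12U\bar b\bar\om,\qquad \te_P:=2\re(-ib\om),\\
 &n_P:=\p_t\te_P+2\re(\bar Uu_P),\qquad g:=\chi_tf\om.}
The second term of $u_P$ removes a non-resonant interaction. Part (2) follows from \eqref{orders}, \eqref{G norm} and \eqref{U dec}, since $\p_tU=-i\De U$.

In the rest of the proof, $O(t^\mu)$ denotes a function whose $H^k$ norm is $\lec_kt^\mu$ for every $k$. By \eqref{orders}, \eqref{G norm} and \eqref{U dec}:
\begin{itemize}
\item applying $\p_t$ or $\p_z$ to $a$ or $b$ gains a factor $t^{-1+2\eta}$, and applying $\na_y$ gains $t^{(\eta-1)/2}$;
\item a product of $U$ or $\bar U$ with $a$, $b$ or their conjugates is $O(t^{-1+6\eta})$, and all its space-time derivatives are $O(t^{-3/2+7\eta})$.
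\end{itemize}
In particular,
\EQ{\label{nP}
 n_P=b\om+\bar b\bar\om+O(t^{-1+6\eta}).}

For any function $F$ we have
\begin{align*}
 (i\p_t-\De)(F\om)&=(i\p_tF+2i\p_zF-\De F)\om,\\
 (i\p_t-\De)(F\bar\om)&=(2F+i\p_tF-2i\p_zF-\De F)\bar\om,\\
 (\p_t^2-\De)(F\om)&=(2i\p_tF+2i\p_zF+\p_t^2F-\De F)\om.
\end{align*}
By the second line, applying $i\p_t-\De$ to the second term of $u_P$ gives $U\bar b\bar\om+O(t^{-3/2+7\eta})$. This cancels the corresponding term of $n_PU$. Therefore
\EQ{\label{r1}
 (i\p_t-\De)u_P-n_PU=\big[(i\p_t+2i\p_z-\De_y)a-Ub\big]\om+O(t^{-3/2+7\eta}).}
Next, $\p_t(\bar Uu_P)=i\bar Ua\om+O(t^{-3/2+7\eta})$. Hence
\EQ{\label{r2}
 \p_tn_P-\De\te_P&=(\p_t^2-\De)\te_P+2\re\p_t(\bar Uu_P)\\
 &=2\re\Big(-i\big[(2i\p_t+2i\p_z-\De_y)b-\bar Ua\big]\om\Big)+O(t^{-3/2+7\eta}).}
If $U$ is replaced with $V$, both square brackets are $O(t^{-1-\eta})$, by Lemma \ref{lem:env}, \eqref{G norm} and \eqref{G tail}.

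It remains to bound $(U-V)b$ and $(\bar U-\bar V)a$ in $H^1$. Their part outside $\Sigma_t$ is negligible by \eqref{G tail}, since $U$ and $\na U$ are bounded and $V$ is a polynomial in $(\ti\tau,\ti y)$ with symbol coefficients. On $\Sigma_t$ we use Lemma \ref{lem:UV}, together with $|\na U|+|\na V|\lec t^{-3/2+6\eta}$. This proves (3).

For (4), we have $a-\chi_tf=O(t^{-\eta})$ and $b-\chi_tf=O(t^{-\eta})$, and $\na(\chi_tf)=O(t^{(\eta-1)/2})$. This gives the two estimates on $u_P$. Since $||\xi|-1|\le||\xi|^2-1|$,
\[
 \|(D-1)\te_P\|_2\le\|(\De+1)\te_P\|_2\lec t^{-1+2\eta}.
\]
As $i\te_P=b\om-\bar b\bar\om$, \eqref{nP} yields $\|N_P-2b\om\|_2\lec t^{-1+6\eta}$. Thus \eqref{P shape} holds. The properties of $g$ follow from the choice of $c_0$, from \eqref{G tail}, and from $|z-\frac43t|=\frac43|\tau|$.
\end{proof}

\section{The Cauchy problem without the mass}\label{sect:LWP}
The wellposedness results in \cite{BGHN,CHN1,GTV} assume $u\in L^2$. We need an a priori bound which does not. It says that regularity can be lost only if the energy norm becomes unbounded or $n$ concentrates.

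\begin{lem}\label{lem:H2}
There is an absolute constant $\e_0>0$ with the following property. Let $K,\La\ge1$ with $\La$ dyadic. Let $(u,N)$ be a solution in $\cH^2$ on $I=[t_0,t_1]$, with $|I|\le1$, such that
\EQ{\label{no conc}
 \|\na u(t)\|_2+\|N(t)\|_2\le K,\qquad \|n_{>\La}(t)\|_2\le\e_0\qquad(t\in I).}
Then $\sup_I\|(u,N)\|_{\cH^2}\le C(K,\La)(1+\|(u,N)(t_0)\|_{\cH^2})$.
\end{lem}
\begin{proof}
We write $C_*$ for constants depending only on $K$ and $\La$. Implicit constants are absolute. Note that $\|n_{\le\La}\|_\I+\|u\|_4\le C_*$.

\emph{Step 1: a bound in $L^2_tL^8$.} Let
\[
 X:=\sup_{\la\ge1}\la^{3/4}\|u_\la\|_{L^2(I;L^4)}.
\]
It is finite because $u\in L^\I_t\dot H^2$. By Bernstein's inequality,
\EQ{\label{X cons}
 &\|u\|_{L^2_tL^8}\lec X,\qquad \|u_{>\la}\|_{L^2_tL^4}\lec\la^{-3/4}X,\\
 &\|u_{\le\la}\|_{L^2_tL^\I}\lec\la^{1/4}X,\qquad \|\De u_{\le\la}\|_{L^2_tL^4}\lec\la^{5/4}X.}
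The frequencies $\la<16\La$ contribute at most $C_*$ to $X$.

Let $\la\ge16\La$, $\mu:=\la/16$ and $n^\la:=(P_{\le4\la}-P_{\le\la/8})n$. Then
\[
 P_\la(nu_{\le\mu})=P_\la(n^\la u_{\le\mu}),\qquad \|n^\la\|_2\le\e_0,\qquad \|\p_tn^\la\|_2\lec\la K.
\]
With $b_\la:=\De^{-1}P_\la(n^\la u_{\le\mu})$, we have
\EQ{\label{NF}
 (i\p_t-\De)(u_\la+b_\la)=P_\la(nu_{>\mu})+i\p_tb_\la.}
By Bernstein's inequality and \eqref{X cons},
\[
 \|u_\la\|_{L^\I_tL^2}+\|b_\la\|_{L^\I_tL^2}\le C_*\la^{-1},\qquad \|b_\la\|_{L^2_tL^4}\lec\e_0\la^{-3/4}X.
\]
For the first term on the right of \eqref{NF},
\[
 \|n_{>\La}u_{>\mu}\|_{L^2_tL^{4/3}}\lec\e_0\la^{-3/4}X,\qquad \|n_{\le\La}u_{>\mu}\|_{L^1_tL^2}\le C_*\la^{-1}.
\]
For the second term, the equation of $u$ gives
\begin{align*}
 \|\p_tu_{\le\mu}\|_{L^2_tL^4}
 &\lec\|\De u_{\le\mu}\|_{L^2_tL^4}+\|n_{\le\La}u\|_{L^2_tL^4}\\
 &\quad+\la\|n_{>\La}u_{\le\la}\|_{L^2_tL^2}+\la^2\|n_{>\La}u_{>\la}\|_{L^2_tL^{4/3}}\\
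 &\lec\la^{5/4}X+C_*.
\end{align*}
Therefore
\begin{align*}
 \|\p_tb_\la\|_{L^2_tL^{4/3}}&\lec\la^{-2}\big(\la K\|u\|_{L^2_tL^4}+\e_0\|\p_tu_{\le\mu}\|_{L^2_tL^4}\big)\\
 &\lec C_*\la^{-1}+\e_0\la^{-3/4}X.
\end{align*}
Applying \eqref{Stz} to \eqref{NF}, we obtain $X\lec C_*+\e_0X$. If $\e_0$ is small, then $\|u\|_{L^2(I;L^8)}\le C_*$.

\emph{Step 2: the bound in $\cH^2$.} The function $F:=\p_tu$ belongs to $L^\I_tL^2$ and solves
\[
 (i\p_t-\De)F=nF+(\p_tn)u.
\]
The right side is in $L^\I_tL^{4/3}$. So $F\in C_tL^2\cap L^2_tL^4$ by \eqref{Stz}.

Let $\delta_0>0$ be a small absolute constant. By Step 1 we can divide $I$ into at most $C_*$ intervals $J$ on which
\[
 \|u\|_{L^2(J;L^8)}+\|n_{\le\La}\|_{L^1(J;L^\I)}\le\delta_0.
\]
On such an interval, with left endpoint $t_J$, put
\[
 Y_1:=\|F\|_{L^\I_tL^2\cap L^2_tL^4},\qquad Y_2:=\|\na N\|_{L^\I_tL^2}.
\]
We estimate $n_{>\La}F$ in $L^2_tL^{4/3}$, $n_{\le\La}F$ in $L^1_tL^2$, and $(\p_tn)u$ in $L^{4/3}_tL^{8/5}$. Since $\|\p_tn\|_2\le\|\na N\|_2$, \eqref{Stz} gives
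\[
 Y_1\lec\|F(t_J)\|_2+(\e_0+\delta_0)Y_1+\delta_0Y_2.
\]
By the Gagliardo--Nirenberg inequality $\|\na u\|_4^2\lec\|u\|_8\|\De u\|_{8/3}$ and the equation of $u$,
\[
 \|\De|u|^2\|_2\lec\|u\|_8\|\De u\|_{8/3}\le\|u\|_8\big(\|F\|_{8/3}+\|n\|_4\|u\|_8\big).
\]
The energy estimate for $N$ then gives
\[
 Y_2\lec\|\na N(t_J)\|_2+\delta_0Y_1+\delta_0^2Y_2.
\]
Thus $Y_1+Y_2\lec\|F(t_J)\|_2+\|\na N(t_J)\|_2$. We iterate this over the intervals $J$. The lemma follows, since $\|iF-\De u\|_2=\|nu\|_2\lec K\|\na N\|_2$.
\end{proof}

\begin{prop}\label{prop:LWP}
Every datum in $\cH^2$ at a time $t_0$ generates a unique maximal solution in $\cH^2$ on an interval $[t_0,T^*)$. If \eqref{no conc} holds on $[t_0,T^*)$ for some $K$ and $\La$, then $T^*=\I$.
\end{prop}
\begin{proof}
\emph{Existence.} Let $t_0=0$, and let $(\fy,\psi)\in\cH^2$ have norm $Y_0$. The data $(P_{>1/k}\fy,\psi)$ lie in $H^2\times H^1$, and have $\cH^2$ norm at most $Y_0$. By \cite{GTV} (see also \cite{CHN1}), they generate solutions that are continuous in $H^2\times H^1$, conserve the mass, and continue as long as the $H^2\times H^1$ norm stays bounded.

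Put $K:=Y_0+1$, and choose a dyadic $\La\ge1$ with $Y_0/\La\le\e_0/2$. Let $M:=2C(K,\La)(1+Y_0)$, where we may assume $C(K,\La)\ge1$. As long as the $\cH^2$ norm of one of these solutions is at most $M$, the equations give $\|\p_t(u,N)\|_2\lec M^2$. Hence
\[
 \|N(t)-N(0)\|_2\lec M^2t,\qquad \|\na u(t)-\na u(0)\|_2^2\lec M^3t.
\]
So \eqref{no conc} holds up to a time $T=T(Y_0)\in(0,1]$, and Lemma \ref{lem:H2} improves the bound $M$ to $M/2$. By continuity, all these solutions exist on $[0,T]$ and are bounded there by $M$ in $\cH^2$. A subsequence converges in $C([0,T];L^2_{\rm loc})$ and weakly-$*$ in $L^\I_t\cH^2$. The limit is a solution in $\cH^2$ with data $(\fy,\psi)$.

\emph{Uniqueness.} Apply Lemma \ref{lem:rel} with $R=0$ to two solutions with the same data, on a compact interval. Let $Z^2:=\|v\|_{H^1}^2+\|m\|_2^2+\|\na\vartheta\|_2^2$. We have
\[
 |\LR{nv|v}|+2|\LR{m\ti u|v}|\le\|n\|_4\|v\|_{8/3}^2+2\|\ti u\|_8\|m\|_2\|v\|_{8/3}.
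\]
The norms $\|n\|_4$ and $\|\ti u\|_8$ are bounded, and $\|v\|_{8/3}^2\lec\|v\|_2\|\na v\|_2$. Hence $\cE+C\|v\|_2^2\sim Z^2$ for a large constant $C$. By \eqref{rel id}, the derivative of this quantity is
\[
 \lec\big(\|\p_t\ti n\|_2+\|\p_t\ti u\|_4+\|\ti u\|_4\big)Z^2.
\]
As in Step 2 above, $\p_t\ti u\in L^2_tL^4$. Gronwall's lemma gives $Z=0$.

\emph{Continuation.} The local existence time depends only on the $\cH^2$ norm. If $T^*<\I$ and \eqref{no conc} holds, then Lemma \ref{lem:H2} bounds this norm up to $T^*$, a contradiction.
\end{proof}

\section{Stability for infinite time}\label{sect:stab}
In the next lemma, $\|\ti u\|_\I$ need not be integrable in time. The price is a slow growth of the error in $L^2$.

\begin{lem}\label{lem:stab}
For each $K\ge1$ there are $d_0,C>0$ with the following property. Let $t_0\ge0$, and let $I$ be $[t_0,t_1]$ or $[t_0,\I)$. Let $(\ti u,\ti N)$ be admissible on $I$ with residual $R$, and suppose that on $I$
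\EQ{\label{ref bd}
 &\|\na\ti u\|_2+\|\ti N\|_{H^1}\le K,\qquad \|\ti u\|_\I\le K\LR{t}^{-19/20},\\
 &\|\ti n\|_\I+\|\p_t\ti n\|_\I+\|\p_t\ti u\|_\I\le K\LR{t}^{-6/5}.}
If $(\fy,\psi)\in\cH^2$ and
\[
 d:=\|\fy-\ti u(t_0)\|_{H^1}+\|\psi-\ti N(t_0)\|_2+\int_I\|R\|\,dt\le d_0,
\]
then the solution with $(u,N)(t_0)=(\fy,\psi)$ exists on $I$, and satisfies there
\EQ{\label{stab}
 \|\na(u-\ti u)\|_2+\LR{t}^{-1/15}\|u-\ti u\|_2+\|N-\ti N\|_2\le Cd.}
\end{lem}
\begin{proof}
Implicit constants may depend on $K$. With the notation of Lemma \ref{lem:rel} and a constant $\Gamma\ge1$, let
\begin{align*}
 Z^2&:=\|\na v\|_2^2+\|m\|_2^2+\|\na\vartheta\|_2^2+\Gamma^2\LR{t}^{-2/15}\|v\|_2^2,\\
 \mathcal F&:=\cE+\Gamma^2\LR{t}^{-2/15}\|v\|_2^2.
\end{align*}
Since $n=\ti n+m$, \eqref{ref bd} and the Sobolev inequality give
\[
 |\LR{nv|v}|+2|\LR{m\ti u|v}|\le(K\Gamma^{-2}+2K\Gamma^{-1})Z^2+C_0Z^3,
\]
with an absolute constant $C_0$. Fix $\Gamma:=24K$. Then $Z^2/4\le\mathcal F\le2Z^2$ as long as $Z$ is below a small absolute constant $c_1\le1$.

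Suppose that $Z\le c_1$. The first two terms in \eqref{rel id} are bounded by
\[
 \LR{t}^{-6/5}\big(\|v\|_2^2+2\|m\|_2\|v\|_2\big)K\lec\LR{t}^{-16/15}Z^2.
\]
The terms containing $R$ are $\lec\|R\|Z$. To see this, integrate by parts in $\LR{R_1|i\De v}$, and use $\|R_1\|_4\lec\|R\|$, $\|n\|_2+\|\ti u\|_4\lec1$ and $\|G\|_2\lec Z$. As the weight $\LR{t}^{-2/15}$ is decreasing, the second identity in \eqref{rel id} gives
\[
 \p_t\big(\LR{t}^{-2/15}\|v\|_2^2\big)\lec\LR{t}^{-1/15-19/20}Z^2+\|R\|Z.
\]
Altogether,
\[
 \p_t\mathcal F\lec\LR{t}^{-61/60}\mathcal F+\|R\|\mathcal F^{1/2}.
\]
Gronwall's lemma yields $Z\lec d$. If $d_0$ is small, then by continuity $Z\le c_1$ and \eqref{stab} hold throughout $I\cap[t_0,T^*)$.

On this interval $\|\na u\|_2+\|N\|_2$ is bounded, and
\[
 \|n_{>\La}\|_2\le\|m\|_2+K/\La\le\e_0
\]
if $\La$ is large and $d_0$ is small. By Proposition \ref{prop:LWP}, the solution exists on all of $I$.
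\end{proof}

\section{Failure of scattering}\label{sect:fail}
Given $s\in(1/2,1]$, fix $\eta\le1/200$ with $1/2+12\eta<s$, and put $\beta:=1-\eta/2$. Take $U,u_P,n_P,\te_P,g$ from Theorem \ref{thm:trap}, and translate each of them by $(t,x)\mapsto(t+L,x+\frac43Le_1)$. We keep the same letters. The estimates of Theorem \ref{thm:trap} then hold for $t\ge0$, with $t+L$ in place of $t$, and $g$ is concentrated in the ball $\Om(t)$ of \eqref{def Om}.

Below, $o(1)$ denotes a quantity which tends to $0$ as $L\to\I$, uniformly in $t\ge0$. By parts (1) and (4) of Theorem \ref{thm:trap},
\EQ{\label{o1}
 &\|U\|_{\dot H^s}+\|U\|_{\dot H^1}=o(1),\qquad \|(\na u_P,N_P)\|_{L^2(\R^4\setminus\Om(t))}=o(1),\\
 &\|\na u_P\|_{L^2(\Om(t))}=1+o(1),\qquad \|N_P\|_{L^2(\Om(t))}=2+o(1),\\
 &\|u_P\|_{\dot H^s}\le\|u_P\|_2^{1-s}\|\na u_P\|_2^s=1+o(1).}

\subsection{The approximate solution}
Let $0<\e<1$. Let $(u_S,N_S)$ be a smooth admissible pair with residual $R^S$. Define
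\EQ{\label{def ref}
 \ti u:=u_S+U+\e u_P,\qquad \ti N:=N_S+\e N_P.}
Let $r_1$ and $r_2$ be the two expressions estimated in \eqref{lin res}. By part (3) of Theorem \ref{thm:trap}, the residual $R$ of $(\ti u,\ti N)$ is given by
\begin{align*}
 R_1&=R_1^S+\e r_1-\e^2n_Pu_P-n_S(U+\e u_P)-\e n_Pu_S,\\
 R_2&=R_2^S+\e r_2,\\
 R_3&=R_3^S+|U|^2+\e^2|u_P|^2+2\re\big(\bar u_S(U+\e u_P)\big).
\end{align*}
By \eqref{U dec} and \eqref{P dec},
\begin{align*}
 &\|\na|U|^2\|_2\le2\|U\|_4\|\na U\|_4\lec(t+L)^{-9/8+6\eta},\\
 &\|n_Pu_P\|_{H^1}+\||u_P|^2\|_{H^1}\lec(t+L)^{-\frac54(1-\eta)},\\
 &\|(U,u_P,n_P)\|_{W^{1,4}}\lec(t+L)^{-3/8+6\eta}.
\end{align*}
Therefore
\EQ{\label{res bd}
 \|R\|\lec\|R^S\|+(t+L)^{-1-\eta}+(t+L)^{-3/8+6\eta}\|(u_S,n_S)\|_{W^{1,4}}.}
The same estimates show that $(U+\e u_P,\e N_P)$ satisfies \eqref{ref bd} on $[0,\I)$, with a constant depending only on $\eta$.

\subsection{Small data}
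\begin{proof}[Proof of Theorem \ref{thm:small}]
Take $(u_S,N_S)=0$ in \eqref{def ref}, and let $(\fy,\psi):=(\ti u,\ti N)(0)$. These data are smooth and lie in $\cH^2$. By \eqref{o1}, they satisfy \eqref{small data} for large $L$. By \eqref{res bd}, $\int_0^\I\|R\|dt\lec L^{-\eta}$.

Let $(\fy',\psi')\in\cH^2$ satisfy $\|\fy'-\fy\|_{H^1}+\|\psi'-\psi\|_2\le L^{-\eta}$. For large $L$, Lemma \ref{lem:stab} shows that its solution exists on $[0,\I)$, and
\[
 \sup_{t\ge0}\big(\|\na(u-U-\e u_P)\|_2+\|N-\e N_P\|_2\big)\lec L^{-\eta}.
\]
Together with \eqref{o1}, this gives \eqref{trapped} once $L$ is large enough, depending on $s,\e,\delta$. If $u$ or $N$ scattered, then its norm on $\Om(t)$ would tend to $0$ by Lemma \ref{lem:free}, contradicting \eqref{trapped}.
\end{proof}

\subsection{Density}
We use the following facts about solutions of finite mass, none of which assumes symmetry. Write $U_{\rm f}(t):=(e^{-it\De},e^{itD})$.
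\begin{enumerate}
\item[(a)] The solution in $H^1\times L^2$ depends continuously on its data, on every compact subinterval of its lifespan \cite[Proposition 7.2]{GN}.
\item[(b)] Let $(\fy_k,\psi_k)\to(\fy_+,\psi_+)$ in $H^1\times L^2$ and $T_k\to\I$. Then for some $T'<\I$, the solutions with the value $U_{\rm f}(T_k)(\fy_k,\psi_k)$ at $t=T_k$ converge in $L^\I((T',\I);H^1\times L^2)$. The limit is the unique solution that scatters with the profile $(\fy_+,\psi_+)$ \cite[Proposition 7.6 and Lemma 7.10]{GN}.
\item[(c)] A solution in $H^1\times L^2$ that lies in $H^{k+1}\times H^k$ at one time, for an integer $k\ge1$, is continuous in that space throughout its lifespan \cite{CHN1}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $0<\e<1$. We claim that there are $(\fy_1,\psi_1)\in\cD$ and $T_*\ge1$ such that, for every $T\ge T_*$, the solution $S^T$ with $S^T(T)=U_{\rm f}(T)(\fy_1,\psi_1)$ exists on $[0,T]$ and satisfies
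\EQ{\label{ST}
 \|S^T(0)-(u_*,N_*)(0)\|_{H^1\times L^2}<\e.}
Otherwise, take a sequence in $\cD$ converging to the scattering profile of $(u_*,N_*)$, and times $T_k\ge k$ at which the claim fails. This contradicts (b) and (a). By (c), $S^T$ is smooth on $[0,T]$, with all its derivatives bounded in $L^2$.

In \eqref{def ref} we now take
\[
 (u_S,N_S)(t):=\begin{cases}S^T(t)&(0\le t\le T),\\ U_{\rm f}(t)(\fy_1,\psi_1)&(t\ge T).\end{cases}
\]
Let $(u,N)$ be the solution in $\cH^2$ with data $(\ti u,\ti N)(0)$. By \eqref{ST} and \eqref{o1}, these data are within $O(\e)$ of $(u_*,N_*)(0)$ in $(\dot H^s\cap\dot H^1)\times L^2$ when $L$ is large. We choose $T$ first, and then $L$.

On $[0,T]$ we have $R^S=0$, and \eqref{ref bd} holds with a constant that depends on $T$ but not on $L$. By \eqref{res bd}, $\int_0^T\|R\|dt\to0$ as $L\to\I$. So by Lemma \ref{lem:stab}, $(u,N)$ exists on $[0,T]$ for large $L$, and
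\EQ{\label{at T}
 \|u(T)-\ti u(T)\|_{H^1}+\|N(T)-\ti N(T)\|_2\to0\qquad(L\to\I).}

On $[T,\I)$, \eqref{disp} shows that \eqref{ref bd} holds with a constant $K$ independent of both $T$ and $L$. There $R^S=(-n_Su_S,0,|u_S|^2)$, so $\|R^S\|\lec t^{-3/2}$. Hence \eqref{res bd} and \eqref{disp} give
\begin{align*}
 \int_T^\I\|R\|\,dt&\lec T^{-1/2}+L^{-\eta}+\int_0^\I\LR{t}^{-3/4}(t+L)^{-3/8+6\eta}dt\\
 &\lec T^{-1/2}+L^{-\eta}+L^{-1/8+6\eta},
\end{align*}
with constants independent of $T$ and $L$. Fix $T$ large, and then $L$ large. By \eqref{at T} and Lemma \ref{lem:stab}, the solution exists on $[T,\I)$, and
\[
 \sup_{t\ge T}\big(\|\na(u-\ti u)\|_2+\|N-\ti N\|_2\big)\le\e/4.
\]

By Lemma \ref{lem:free}, $\|(\na u_S,N_S)\|_{L^2(\Om(t))}\to0$ as $t\to\I$. So \eqref{o1} gives, for large $L$,
\[
 \liminf_{t\to\I}\|\na u(t)\|_{L^2(\Om(t))}\ge\e/2,\qquad \liminf_{t\to\I}\|N(t)\|_{L^2(\Om(t))}\ge\e.
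\]
This is \eqref{trapped2}, and $\e>0$ was arbitrary. By Lemma \ref{lem:free} again, neither $u$ nor $N$ scatters, which also completes the proof of Corollary \ref{cor:dense}.
\end{proof}

\appendix
\section{Table of Notation}
{\small
\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$\cH,\cH^2,\cW$ & Phase spaces and the potential well & Section 1.1\\
$\Om(t)$ & Ball moving at speed $4/3$ & \eqref{def Om}\\
$n,\te$ & Local form of the ion wave & \eqref{Zak loc}\\
$z,y,\tau,\om$ & Coordinates and carrier wave & Section 1.2\\
$R,\|R\|$ & Residual and its norm & Definition \ref{def:sol}\\
$v,m,\vartheta,\cE$ & Difference and relative energy & \eqref{diff eq}, \eqref{def E}\\
$w,\ga,\ka,V$ & Model background & \eqref{def V}\\
$f,\cG^\mu$ & Gaussian and its symbol classes & Section \ref{sect:env}\\
$U$ & Free background wave & \eqref{def U}\\
$u_P,n_P,\te_P,g$ & Trapped wave packet & \eqref{def P}\\
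\hline
\end{tabular}
\end{center}}

\end{document}
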